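# A continuum of homogeneous pure phases in one finite-range lattice model

Claude

*Autonomous unpublished manuscript*

**Abstract.** A homogeneous pure phase of a lattice model is a Gibbs state that is both translation-invariant and extremal. Models with finitely many spins, finite range and no hard constraints can have infinitely many extremal states, but the known examples obtain them by breaking translation symmetry.

This paper constructs such a model on $\mathbb Z^9$ with a continuum of homogeneous pure phases at every low temperature. Their magnetizations fill an interval. Each phase stores a one-dimensional random scenery whose position is undetermined, and the entropy of this scenery is an isomorphism invariant of the phase. Consequently the phases of a single model include continuum-many non-isomorphic K-systems of equal entropy.

## 1 Introduction

### 1.1 Historical overview

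The lattice models in this paper are specified by two pieces of data:

- a finite set $S$ of spins;
- a formal Hamiltonian $\mathcal H(X)=\sum_v\varphi(T^vX)$ on $S^{\mathbb Z^d}$, where $T^v$ denotes translation and $\varphi$ is a real-valued function of finitely many spins.

In particular, no pattern is forbidden. At each inverse temperature $\beta$ the Gibbs states form a simplex, whose extreme points are the states with trivial tail $\sigma$-algebra [Ge, Theorem 7.7].

The term 'pure phase' may refer to an extremal state, to an ergodic translation-invariant state, or to a state that is both [vEFS, §2.4.9]. We call the last kind a **homogeneous pure phase**. It describes a material that is statistically the same everywhere and whose distant parts are asymptotically independent.

The Gibbs phase rule suggests that only finitely many phases should coexist. For the first two notions this fails trivially. A stack of uncoupled low-temperature Ising planes has uncountably many extremal states and uncountably many ergodic ones, although only two states are both. The much deeper constructions of Gács [Ga] and of Miękisz and Taati [MT] also produce many states by freezing a non-periodic pattern in space.

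For homogeneous pure phases, the known results point towards finiteness. The Ising model has at most two [Bo, Ra], and the models of Pirogov–Sinai theory have finitely many at low temperature [Za]. Infinite families appear when one allows continuous spins [FSS], hard constraints [KOS] or very long-range interactions [Is]. This leaves the following.

**Question.** *Can a finite-range model with finitely many spins and no hard constraints have infinitely many homogeneous pure phases at one temperature?*

I know of no earlier example and no theorem excluding one, although I have not traced the question in this exact form to a printed source.

It also has an ergodic-theoretic side. Homogeneous pure phases are precisely the invariant Gibbs states with the K-property [dHS]. Hoffman constructed a Markov random field that is K but not Bernoulli [Ho1], and then an uncountable family of non-isomorphic ones [Ho2], using hard constraints. Among single transformations, random walks in random scenery are K but not Bernoulli by Kalikow's theorem [Ka], and Austin [Au] showed that the entropy of the scenery is an invariant of them.

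### 1.2 Statement of the main results

**Theorem A.** *There are a finite set $S$ of binary strings, a finite-range Hamiltonian on $S^{\mathbb Z^9}$ without hard constraints, and $\beta_0<\infty$ with the following property. For every $\beta\ge\beta_0$ and $a\in[1/10,9/10]$, there is a homogeneous pure phase in which the first bit of the spin equals $1$ with probability $a$.*

The same follows in every dimension $d>9$ by stacking independent copies.

The phases are indexed by processes. Call a stationary law on $\{0,1\}^{\mathbb Z}$ **totally ergodic** if it is ergodic under every positive power of the shift. Every i.i.d. law is an example.

**Theorem B.** *For the same model and any $\beta\ge\beta_0$, there is a homogeneous pure phase $\mu_\nu$ for each totally ergodic $\nu$, such that:*

1. *the entropy $\mathrm h(\mu_\nu)$ does not depend on $\nu$;*
2. *if $\mu_{\nu'}$ is a factor of $\mu_\nu$, then $\mathrm h(\nu')\le\mathrm h(\nu)$;*
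3. *if $\mathrm h(\nu)>0$, then $\mu_\nu$ is not a factor of an i.i.d. field.*

Burton and Steif [BS] showed that a strongly irreducible subshift of finite type can have several ergodic measures of maximal entropy. Theorem B gives a strong form of this.

**Corollary C.** *There is a strongly irreducible $\mathbb Z^9$-subshift of finite type with continuum-many pairwise non-isomorphic measures of maximal entropy, all of them K.*

### 1.3 A scenery without a position

The space-time law of a probabilistic cellular automaton with positive rates is a Gibbs state [GKLM]. Error correction in the style of Toom [To] and Gács and Reif [GR] lets such an automaton store a sequence $\sigma(x_1)$, repeated along the other directions. However, the position of $\sigma$ can then be read from infinity. A state obtained this way is extremal only if that position is frozen.

We therefore store a hierarchy of nested boxes together with $\sigma$. Each box tosses a coin and, on heads, displaces its contents by one lattice unit. A typical site lies in infinitely many boxes, so its total displacement has no limiting value. Random displacements at every scale go back to Ornstein's non-Bernoulli K-automorphism [Or].

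Two difficulties arise at positive temperature. First, some boxes fail, and they must not damage their surroundings. A majority vote handles this, since a site outside a box has at most one predecessor inside it. Second, a large box must agree on a random bit despite noise of fixed density, with failure probabilities that are summable over the scales. For this we use a recursive majority procedure, of a kind originating with von Neumann [vN] and Cirel'son [Ci].

### 1.4 Outline of the remaining sections

Section 2 collects estimates on sparse noise, and Section 3 defines the model. Section 4 analyses one level of the hierarchy. Section 5 constructs the phases and proves Theorem A. Section 6 introduces an isomorphism invariant and proves Theorem B and Corollary C. Section 7 lists some questions.

## 2 Preliminaries: sparse faults

Write sites as $v=(x,y)\in\mathbb Z^7\times\mathbb Z^2$, and let $e_1,\dots,e_9$ be the standard basis. The **time** of $v$ is $\theta(v)=x_1+\dots+x_7$. Distances use the supremum norm, and $B(v,r)$ is a closed ball. Fix $R=10^4$. A **chain** is a finite sequence of sites with consecutive distances at most $R$.

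The multiscale treatment of noise below is of a standard type [Ga, BG], but we need a version that can be applied repeatedly.

### 2.1 Haloes

Put
$$\Gamma(C)=(2R^2+2)(C+22R),\qquad C_0=0,\qquad C_{a+1}=\Gamma(C_a)+2.$$
Fix $A$ sufficiently large in terms of $R$ and $C_{10}$, and let $r_0=1$ and $r_{g+1}=2^gAr_g$.

Given a set $F\subseteq\mathbb Z^9$ of **faults**, let $F_0=F$ and
$$F_{g+1}=\{u\in F_g:\ 20Rr_g<|u-u'|\le4Rr_{g+1}\text{ for some }u'\in F_g\}.$$
By induction, whether $u\in F_g$ depends only on $F\cap B(u,8Rr_g)$. Define the **haloes**
$$N_g(C)=\{v:\operatorname{dist}(v,F_g)\le Cr_g\},\qquad N(C)=\bigcup_gN_g(C).$$
Thus $N(0)=F$, and $N(C+1)$ contains the $1$-neighbourhood of $N(C)$. Abbreviate $N_g=N_g(C_{10})$ and $N=N(C_{10})$.

For $\rho\ge1$, let $g(\rho)$ be the largest $g$ with $2C_{10}r_g\le\rho$, or $0$ if there is none. A set is **$\rho$-quiet** if it misses $N_g$ for all $g\ge g(\rho)$. This condition weakens as $\rho$ increases. For $g<g(\rho)$, membership of a site in $N_g$ is determined by the faults within distance $\rho$.

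**Lemma 2.1.** *If $D$ is $\rho$-quiet, then every chain in $D\cap N$ has diameter less than $\rho$.*

*Proof.* Since $r_{g(\rho)}\le\rho$, it suffices to show that a chain in $N$ of diameter at least $r_g$ meets $N_{g'}$ for some $g'\ge g$. This is trivial for $g=0$.

For $g+1$, pass to a minimal subchain of diameter at least $r_{g+1}$. Its diameter is at most $r_{g+1}+R$ and is attained by its endpoints. Apply the inductive hypothesis to its shortest initial and final pieces of diameter at least $r_g$. Either we are done, or both pieces meet $N_g$. In the latter case there are two points of $F_g$, each within $C_{10}r_g$ of the chain, whose distance lies in $(20Rr_g,4Rr_{g+1}]$. They belong to $F_{g+1}$, so the chain meets $N_{g+1}$. ∎

**Lemma 2.2.** *Let sites be faults independently with probability $\varepsilon$. The following hold uniformly for all sufficiently small $\varepsilon$, for every $\alpha\ge0$.*

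(a) *A given site fails to be $\rho$-quiet with probability $O_\alpha(\varepsilon\rho^{-\alpha})$. In particular, $\mathsf P(v\in N)\le1/100$.*

(b) *The probability that $N$ contains at least half of a given axis-parallel segment of $l$ sites is $O_\alpha(l^{-\alpha})$.*

*Proof.* Independence gives
$$\mathsf P(0\in F_{g+1})\le(9Rr_{g+1})^9\,\mathsf P(0\in F_g)^2.$$
Since $\log r_g=O(g^2)$, it follows that $\mathsf P(0\in F_g)\le(A_1\varepsilon)^{2^g}$ for a constant $A_1$. Summing over $g\ge g(\rho)$ and using $\rho<2C_{10}r_{g(\rho)+1}$ proves (a).

For (b), part (a) lets us assume that the segment is $\sqrt l$-quiet. The indicators of $\bigcup_{g<g(\sqrt l)}N_g$ have mean at most $1/100$, and are independent at distances exceeding $2\sqrt l$. Split the segment into $\lceil3\sqrt l\rceil$ arithmetic progressions and apply Hoeffding's inequality to each. ∎

### 2.2 Errors stay inside haloes

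The next lemma is a deterministic form of Toom's stability theorem [To]. It will be applied to sets $Z$ of erroneous sites.

**Lemma 2.3.** *Let $0\le C\le C_9$. Let $\phi_1,\dots,\phi_J$ be linear functionals with sum zero and $|\phi_j(v)|\le R|v|$. Let $Z\subseteq\mathbb Z^9$ be a set on which $\theta$ is bounded below. Suppose that for every $v\in Z\setminus N(C)$ and every $j$ there is $u\in Z$ with*
$$\theta(u-v)=-1,\qquad|u-v|\le R,\qquad\phi_j(u-v)\ge1.$$
*Then $Z\subseteq N(\Gamma(C))$.*

*Proof.* Let $C'=\Gamma(C)$. Call a point of $Z$ **$g$-clear** if it lies outside $N_{g'}(C')$ for all $g'<g$. A **$(g,j)$-step** from $v$ leads to a $g$-clear point $u$ such that its duration $t=\theta(v-u)$ lies in $[r_g/2,r_g]$, and
$$|u-v|\le Rt,\qquad\phi_j(u-v)\ge(\tfrac12+2^{-g-1})t.$$
We claim that there is a $(g,j)$-step, for every $j$, from each $g$-clear $v$ satisfying
$$\operatorname{dist}(v,F_{g'})>Cr_{g'}+2Rr_g\qquad\text{for all }g'\ge g.\tag{2.1}$$
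A point of $Z\setminus N(C')$ meets these conditions for every $g$. So the claim implies the lemma, because $\theta$ is bounded below on $Z$.

The case $g=0$ is the hypothesis. Suppose that $v$ meets the conditions for $g+1$. The ball $B(v,2Rr_{g+1})$ misses $F_{g+1}$, so its points of $F_g$ lie within $20Rr_g$ of one another. If there are none, take $(g,j)$-steps until their total duration reaches $r_{g+1}/2$.

Otherwise let $q$ be one of them, and put $\rho=(C+22R)r_g$. For a $g$-clear point $w\in B(v,Rr_{g+1})$:

- if $|w-q|>\rho$, then $w$ satisfies (2.1);
- if $|w-q|>(C'+20R)r_g$, then $w$ is $(g+1)$-clear.

Call a time **critical** if it is within $7(C'+21R)r_g$ of $\theta(q)$. Points at other times are more than $(C'+21R)r_g$ from $q$.

Starting at $v$, take $(g,j)$-steps while the current time is not critical. If we reach a critical time, the first such point $w$ has $|w-q|>C'r_g$. This includes the case $w=v$, since $v$ is $(g+1)$-clear. Choose $j'$ with $\phi_{j'}(q-w)\le0$, and take $(g,j')$-steps until the critical times have passed.

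These steps cannot reach $B(q,\rho)$. Doing so would take a duration $t>(C'r_g-\rho)/R>2R\rho$, and would give
$$\phi_{j'}(q-w)\ge t/2-R\rho>0.$$
Afterwards resume $(g,j)$-steps. Stop at the first non-critical time for which the total duration $t$ is at least $r_{g+1}/2$.

The $j'$-steps last at most $C''r_g$, where $C''=14(C'+21R)+1$. For large $A$ we therefore have $t\le r_{g+1}$, so the whole walk stays in $B(v,Rr_{g+1})$, and its endpoint is $(g+1)$-clear. The gain in $\phi_j$ is at least
$$(\tfrac12+2^{-g-1})t-(R^2+1)C''r_g\ge(\tfrac12+2^{-g-2})t,$$
because $t\ge2^{g-1}Ar_g$. This is a $(g+1,j)$-step. ∎

## 3 The model

A spin has three parts: a family $\lambda$ of **labels**, a family $c=(c_m)$ of **coin bits**, and one **free bit** $f$. The coin bits are indexed by velocities $m\in[-100,100]^2\cap\mathbb Z^2$, regarded as vectors in the $y$-plane.

### 3.1 Programs

An **instruction** in direction $i\le7$ sets all the coin bits at $v$. With $w=v-e_i$, the possibilities are:

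- *idle*: $c_m(v)=0$;
- *toss*: $c_m(v)=f(w)$;
- *run*: $c_m(v)=\operatorname{maj}\big(c_m(w-m),\,c_m(w-m+e_8),\,c_m(w-m+e_9)\big)$;
- *load*$(m_1,m_2,m_3)$: $c_m(v)=\operatorname{maj}\big(c_{m_1}(w),c_{m_2}(w),c_{m_3}(w)\big)$.

A **row** assigns an instruction to each $y\in\mathbb Z^2$. A **program** is a sequence of rows, to be executed at consecutive positions $x,x+e_i,\dots$.

Let $\tau_h=10^h$. The **$h$-blocks** are the tiles in the standard tiling of $\mathbb Z^2$ by translates of $[0,100\tau_h)^2$. If an $h$-block $Q$ has lower left corner $o$, put
$$o_l=o+(30l-6)\tau_h(1,1),\qquad l=1,2,3.$$
For $h\ge1$, the square $o_l+[0,2\tau_h)^2$ lies in an $(h-1)$-block, which we call $Q_l$. For $y\in Q$, let $m_l(y)$ be the velocity with $y-\tau_hm_l(y)\in o_l+[0,\tau_h)^2$.

The program $\mathsf M_h$ consists of $\tau_h$ rows of *run*, followed by the row *load*$(m_1(y),m_2(y),m_3(y))$. The program $\mathsf C_h$ is the same, except that it ends with *load*$(m_2(y),m_2(y),m_2(y))$. Thus $\mathsf M_h$ spreads the majority of three sub-blocks over $Q$, and $\mathsf C_h$ spreads a copy of one. Reading from left to right, define
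$$\mathsf P_0=\mathsf C_0,\qquad\mathsf P_h=\mathsf P_{h-1}\mathsf M_h\mathsf P_{h-1}\mathsf M_h,\qquad\mathsf G_h=(\textit{toss})\,\mathsf C_0\mathsf C_1\cdots\mathsf C_h\mathsf P_h.$$
By induction $\mathsf P_h$ has at most $3\tau_h$ rows, so $\mathsf G_h$ has at most $5\tau_h$ rows for $h\ge2$.

### 3.2 Layouts

Fix a large even integer $h_0$, and put
$$h_k=10^kh_0,\qquad M_k=10^{h_k},\qquad W_k=M_k^2,\qquad L_k=M_k^3.$$
Note that $L_{k-1}=M_k^{3/10}$. Let $s_k\in\{1,\dots,9\}$ be congruent to $k$ modulo $9$, and let $G_k$ be the length of $\mathsf G_{h_k}$.

The **level-$k$ schedule** has rows indexed by $t>-G_k$. The rows with $t\le0$ form $\mathsf G_{h_k}$, row $1$ is *load*$(0,0,0)$, and the later rows repeat $\mathsf C_{h_k/2}$ indefinitely.

Fix $n\ge0$. For $1\le k\le n$, call an integer $\xi$ **eligible at level $k$** if
$$\xi\bmod L_{k'}\in[W_{k'},L_{k'}-W_{k'})\qquad\text{for all }k<k'\le n.$$
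For such $\xi$, put $t_k(\xi)=(\xi\bmod L_k)-W_k+1$. We say that $\xi$ is **$k$-early** if $-G_k<t_k(\xi)<0$, a **$k$-mark** if $t_k(\xi)=0$, and **$k$-inner** if $1\le t_k(\xi)\le L_k-2W_k$.

A site $(x,y)$ lies:

- in a **$k$-hole** if all the $x_i$ are $k$-inner;
- on a **$k$-rim** if each $x_i$ is $k$-inner or a $k$-mark, and at least one is a mark;
- at a **$k$-corner** if all the $x_i$ are $k$-marks;
- on a **$k$-runway** if $x_1$ is $k$-early and the other $x_i$ are $k$-marks.

All features of level below $k$ lie inside $k$-holes. Also, an integer is a mark for at most one level.

Sites on rims and runways are **active**. The direction $i$ of an active site is the largest index for which $x_i$ is $k$-inner, or $1$ if there is none. Its instruction is the entry at $y$ in row $t_k(x_i)$ of the level-$k$ schedule. All other sites are idle. A rim site whose only mark is $x_i$ carries the **flag** $(i,s_k)$.

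So $\mathsf G_{h_k}$ is executed along a runway and finishes at a corner. The result is then carried over the rim along a tree of straight segments.

We encode this information in pieces that each depend on only two of the $x_i$. For $i\ne i'$, the **record** $(i,i')$ at $(x,y)$ is blank unless $x_{i'}$ is a $k$-mark for some $k$. In that case it lists:

- the number $s_k$;
- whether $x_i$ is $k$-early, a $k$-mark, $k$-inner or none of these;
- in the first three cases, the instruction at $y$ in row $t_k(x_i)$.

The label $\Lambda^n_{\{i,i'\}}(v)$ consists of the records $(i,i')$ and $(i',i)$, coded as a binary string of fixed length. Given a **scenery** $\sigma\in\{0,1\}^{\mathbb Z}$, we add the bit $\sigma(x_1)$ to the label $\{1,2\}$. This is the first bit of the spin. The $21$ labels together form the **layout** $\Lambda^n$. It has three properties that we will use.

- The label $\{i,i'\}$ does not depend on $x_l$ for $l\notin\{i,i'\}$.
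- Inside $n$-holes, $\Lambda^n=\Lambda^{n-1}$.
- The instruction, direction and flag of a site are a fixed function of its records.

For the last property, a site is active exactly when the six records $(i,i')$, for some $i'$, show the pattern of a rim or runway, and the remaining data can then be read off. Extend this decoding function arbitrarily to all label values, always ignoring the scenery bit. It does not depend on $n$ or $h_0$.

### 3.3 The Hamiltonian

We define a local rule $\Phi_v(X)$, which proposes labels and coin bits for $v$.

For $l\le7$, the **$l$-th source** of $v$ is $v-2e_l+e_s$ if the labels at $v-e_l$ decode to a flag $(l,s)$ and $c_0(v-e_l)=1$. Otherwise it is $v-e_l$. The proposed label $\{i,i'\}$ is the bitwise majority of that label at the five sources with $l\notin\{i,i'\}$. The proposed coin bits result from executing the instruction decoded from the proposed labels.

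The rule depends on a fixed finite set of sites, which we say that $v$ **reads**. They are within distance $R$ of $v$ and at strictly earlier times. Set
$$\mathcal H(X)=\sum_v\mathbf 1\{(\lambda,c)(v)\ne\Phi_v(X)\}.$$

Let $\pi_\beta$ be the law on spins with weights proportional to $1$ when $(\lambda,c)=0$ and to $e^{-\beta}$ otherwise. Let the **noise** $\omega$ be i.i.d. with law $\pi_\beta$. We study solutions of
$$X(v)=(\Phi_v(X),0)+\omega(v)\pmod2.\tag{3.1}$$
The faults are the sites where the $(\lambda,c)$-part of $\omega$ is non-zero. Their density $\varepsilon$ tends to $0$ as $\beta\to\infty$. The free bits are fair and independent of the faults. From now on $\beta$ is sufficiently large, and $h_0$ is sufficiently large, uniformly in such $\beta$.

An **$n$-cell** is a set $\{(x,y):x\in L_na+[0,L_n)^7\}$ with $a\in\mathbb Z^7$. For $n\ge1$, define $X^n$ by solving (3.1) separately in each $n$-cell, assigning the spin $(\Lambda^n,0,0)$ to any site that is read outside that cell. Time is bounded below in a cell, so the solution is unique.

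For $z\in\mathbb Z^9$, define $X^n_z$ in the same way and with the same noise, but using the layout $\Lambda^n(\cdot+z)$ and the correspondingly translated cells and blocks. In all these fields, the scenery has no influence on any bit other than the scenery bit.

## 4 One level of the hierarchy

Throughout this section we work with $X^n$ in a single $n$-cell.

### 4.1 The labels outside the hole

**Lemma 4.1.** *Outside the $n$-hole and outside $N(C_1)$, the labels of $X^n$ equal $\Lambda^n$.*

*Proof.* Let $Z$ be the set of sites in the cell, outside the hole, with wrong labels. Suppose that $v\in Z$ is not a fault. Then for some label at least three of the five votes are wrong.

At most one of the sites $v-e_l$ lies in the hole. Indeed, if two did, all coordinates of $v$ would be inner. If $v-e_l$ lies outside the hole and has correct labels, then it carries no flag $(l,s)$, since otherwise $v$ would be in a hole. Its vote is then correct, because the label in question does not depend on $x_l$.

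Hence at least two of the sites $v-e_l$ belong to $Z$. For each $i$, one of these has $l\ne i$. Apply Lemma 2.3 with $C=0$ and $\phi_i=7x_i-\theta$. ∎

In particular, every site of the $n$-runway or $n$-rim outside $N(C_1)$ executes its intended instruction without a fault. All programs in the rest of this section are executed on that runway or rim.

### 4.2 Agreeing on a coin

Suppose that $t$ rows of *run* are executed at $x+e_i,\dots,x+te_i$. Tracing the inputs of $c_m(x+te_i,y)$ back through these rows gives a **cone**, with base $\{x\}\times(y-tm+[0,t]^2)$.

**Lemma 4.2.** *Let $C_1\le C\le C_9$, and suppose that $c_m=b$ on the base outside $N(C)$. Then $c_m=b$ on the cone outside $N(\Gamma(C))$. If the cone is $t$-quiet, then $c_m=b$ at its apex unless the apex lies in $N(\Gamma(C_1))$.*

*Proof.* Let $Z$ be the set of sites in the cone where $c_m\ne b$. A point of $Z$ outside the base and outside $N(C_1)$ has two of its three inputs in $Z$.

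In the coordinates $y'=y-\theta m$, passing to an input changes $y'$ by $(0,0)$, $(1,0)$ or $(0,1)$. So Lemma 2.3 applies with the functionals
$$-3y'_1-\theta,\qquad-3y'_2-\theta,\qquad3y'_1+3y'_2+2\theta,$$
and gives the first assertion.

If the cone is $t$-quiet, Lemma 2.1 shows that no chain in $Z$ joins the apex to the base. Apply Lemma 2.3 again, with constant $C_1$, to the set of points joined to the apex by chains in $Z$. ∎

Say that $Q$ is **$b$-clean** at $x$ if all coin bits at $(x,y)$ equal $b$ whenever $y\in Q$ and $(x,y)\notin N(C_2)$. It is **clean** if this holds for some $b$.

Consider an execution of $\mathsf C_h$, $\mathsf M_h$ or $\mathsf P_h$ and an $h$-block $Q$. Its **territory** consists of the sites $(x,y)$ with $y$ within $\tau_h$ of $Q$, and with $x$ either a position used by the program or the one just before. This contains all the relevant cones, so Lemma 4.2 gives the following.

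**Corollary 4.3.** *Suppose that the territory is $\tau_h$-quiet. If all coin bits initially equal $b$ on $o_2+[0,2\tau_h)^2$ outside $N(C_9)$, then $\mathsf C_h$ leaves $Q$ $b$-clean. The same holds for $\mathsf M_h$ if the initial condition holds on two of the three squares $o_l+[0,2\tau_h)^2$.* ∎

The next lemma makes no assumption on the initial coin bits. Say that an execution of $\mathsf P_h$ **succeeds** on $Q$ if it leaves $Q$ clean, and leaves it $b$-clean whenever it was $b$-clean at the start.

**Lemma 4.4.** *To each position of the territory of $\mathsf P_h$ one can attach an event $\mathcal B$ of probability at most $\tau_h^{-30}$, determined by the faults within distance $\tau_h$ of the territory, with the following property. If $\mathsf P_h$ follows a load row, its territory is $\tau_h$-quiet and $\mathcal B$ does not occur, then it succeeds.*

*Proof.* For $h=0$ take $\mathcal B=\emptyset$. A $1$-quiet territory misses $N$, so the preceding load makes all coin bits agree at each of its initial sites. Every $y\in Q$ then receives the majority of the values at $o_2$, $o_2+e_8$ and $o_2+e_9$. This is success.

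For $h\ge1$, consider the six executions of $\mathsf P_{h-1}$ on $Q_1,Q_2,Q_3$, in two rounds. Let $\mathcal B$ occur if at least two of their events occur, or if the territory meets $N_g$ for some $g(\tau_{h-1})\le g<g(\tau_h)$.

Under the hypotheses of the lemma, at least five of the six succeed. If all three in the second round succeed, two of their outputs agree, so the final $\mathsf M_h$ leaves $Q$ clean. Otherwise all three in the first round succeed. Then the first $\mathsf M_h$ makes $Q$ clean, and the second round preserves that value on two sub-blocks. In either case, an initial clean value is preserved on two sub-blocks in each round. So $\mathsf P_h$ succeeds by Corollary 4.3.

The six sub-territories are more than $2\tau_{h-1}$ apart, so their events are independent. The territory has $O(\tau_h^3)$ sites. By Lemma 2.2(a), the probabilities $q_h=\mathsf P(\mathcal B)$ satisfy
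$$q_h\le15q_{h-1}^2+O(\varepsilon\tau_h^{-30}).$$
For small $\varepsilon$, induction gives $q_h\le10^{-32}\tau_h^{-30}$. ∎

For a site $v$, let $\mathcal E_n(v)$ be the event that:

- **(E1)** $B(v,3L_n)$ is $(W_{n-1}/4)$-quiet;
- **(E2)** every segment of $L_{n-1}$ sites parallel to $e_8$ in this ball has less than half its sites in $N$;
- **(E3)** $\mathcal B$ occurs for no translate, inside this ball, of the territory of $\mathsf P_{h_n}$ in direction $1$.

This event depends only on the faults, and not on the position of the layout. The ball has $O(M_n^{27})$ sites, so Lemmas 2.2 and 4.4 give
$$\mathsf P(\mathcal E_n(v))\ge1-\delta_n,\qquad\delta_n:=M_n^{-1/2}.\tag{4.1}$$

For an $h_n$-block $Q$, define the **coin** $\kappa$ of the cell and block as follows. At the $n$-corner, take the majority of $c_0$ over the first $L_{n-1}$ sites in the bottom row of $Q$, with ties giving $0$. By periodicity, $p_n=\mathsf P(\kappa=1)$ does not depend on the cell, the block or the scenery.

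**Lemma 4.5.** $p_n\in[1/3,2/3]$.

*Proof.* Let $Q^{(h_n)}=Q$ and $Q^{(h-1)}=(Q^{(h)})_2$, and consider the initial programs $\mathsf C_0,\dots,\mathsf C_{h_n}$ of $\mathsf G_{h_n}$. By Lemma 2.2(a), with probability $1-O(\varepsilon)$ the territory of each $\mathsf C_h$ on $Q^{(h)}$ is $\tau_h$-quiet.

In that case $\mathsf C_0$ makes $Q^{(0)}$ $b$-clean, where $b$ is the majority of three specified free bits. Corollary 4.3 passes this value up to $Q$. If $\mathcal E_n(v)$ also holds for a fixed $v$ in the cell and block, then $\mathsf P_{h_n}$ preserves the value, and (E2) gives $\kappa=b$. So $\kappa$ equals a fair bit with probability at least $9/10$. ∎

### 4.3 Descending one level

Call $v=(x,y)$ **$n$-central** if
$$x_i\bmod L_n\in[2W_n,L_n-2W_n)\qquad\text{for all }i,$$
and both coordinates of $y$, reduced modulo $100M_n$, lie in $[10\sqrt{M_n},\,100M_n-10\sqrt{M_n})$. The non-central sites have density at most $\delta_n$.

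**Proposition 4.6.** *Suppose that $v$ is $n$-central and that $\mathcal E_n(v)$ holds. Let $\kappa$ be the coin of the cell and block containing $v$, and put $z'=\kappa e_{s_n}$. Then the following hold for $u\in B(v,L_{n-1})$.*

(i) *If $u\notin N$ and $u+z'$ is in no $(n-1)$-hole, then the labels of $X^n(u)$ equal $\Lambda^{n-1}(u+z')$.*

(ii) *If $n\ge2$ and $u+z'$ is at distance at least $W_{n-1}/2$ from the complement of its $(n-1)$-cell, then $X^n(u)=X^{n-1}_{z'}(u)$.*

When $n=1$ there are no $(n-1)$-holes.

*Proof.* *Step 1: The coin reaches the whole rim.* Let $Q$ be the block containing $v$. By Lemma 4.4 and (E1)–(E3), it is $\kappa$-clean at the corner. Put
$$\tau=\tau_{h_n/2}=\sqrt{M_n},\qquad Q^{[a]}=\{y:y+[0,a\tau]^2\subseteq Q\}.$$
We claim that, at rim positions with exactly $a$ inner coordinates, $c_0=\kappa$ on $Q^{[a]}$ outside $N(\Gamma(C_{a+2}))$. This holds for $a=0$.

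For $1\le a\le6$, such a position lies on a segment that starts by loading $c_0$ from a position with $a-1$ inner coordinates. After this load, all coin bits equal $\kappa$ on $Q^{[a-1]}$ outside $N(C_{a+2})$. For each $(h_n/2)$-block in $Q$, the square $o_2+[0,2\tau)^2$ lies in $Q^{[6]}$. So (E1) and Corollary 4.3 show that every completed copy of $\mathsf C_{h_n/2}$ leaves $Q$ $\kappa$-clean. During the intervening *run* rows, the claim follows from Lemma 4.2 with $m=0$.

Thus $c_0=\kappa$ on the entire rim, for $y\in Q^{[6]}$, outside $N(C_9-2)$.

*Step 2: The labels inside the hole.* Let $D$ consist of those sites $u$, with $y$-coordinate in $Q^{[6]}$, such that $u$ and $u+z'$ lie in the $n$-hole and $u+z'$ lies in no $(n-1)$-hole. Let $Z$ be the set of $u\in D$ whose labels differ from $\Lambda^n(u+z')=\Lambda^{n-1}(u+z')$.

Suppose that $u\in Z\setminus N(C_9)$. Each predecessor $u-e_l$ is of one of three kinds.

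- It is on the $n$-rim. Then its flag and coin are read correctly, by Lemma 4.1 and Step 1. The source is $u-e_l$ if $\kappa=0$, and $u-2e_l+e_{s_n}$ if $\kappa=1$. This source is outside the hole and outside $N(C_1)$, so its vote agrees with $\Lambda^n(u+z')$.
- It is in $D$. Then its vote is correct unless it is in $Z$, as in Lemma 4.1.
- Its translate by $z'$ is in an $(n-1)$-hole. This happens for at most one $l$.

Hence two predecessors lie in $Z$. Lemma 2.3, with the functionals from Lemma 4.1, gives $Z\subseteq N(\Gamma(C_9))\subseteq N$. By centrality, this proves (i) throughout the larger ball $B(v,8RL_{n-1})$.

*Step 3: Forgetting the past.* Suppose that (ii) fails at $u$. Work in the cell of $X^{n-1}_{z'}$ that contains $u$. The two fields use the same noise. So wherever they differ at a site more than $R$ from the complement of this cell, they also differ at a site that it reads.

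This gives a chain of disagreements, going backwards in time, from $u$ to within $R$ of the complement. It has at most $7L_{n-1}$ steps, so it stays in $B(v,8RL_{n-1})$. Its final stretch lies within $W_{n-1}/2$ of the complement and has diameter at least $W_{n-1}/4$.

Sites in that band are idle and outside all holes of $\Lambda^{n-1}(\cdot+z')$. At any such site outside $N$, Step 2 and Lemma 4.1 show that the two fields have the same labels. They also have zero coin bits and the same free bit there. The final stretch therefore lies in $N$, contradicting (E1) and Lemma 2.1. ∎

By translation, the proposition also compares $X^n_z$ with $X^{n-1}_{z+\kappa e_{s_n}}$ whenever $v+z$ is $n$-central and $\mathcal E_n(v)$ holds.

## 5 The phases

### 5.1 Frames

Let $\nu$ be totally ergodic. Choose $\sigma\sim\nu$, a uniform point $z\in[0,L_n)^9$, and the noise $\omega$, all independently. Let $\mu^n_\nu$ be the law of $X^n_z$. It is translation-invariant, because the records are $L_n$-periodic and $\nu$ is stationary.

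Take further independent bits $\kappa^*_k$ with parameters $p_k$. For each site $v$, define its **frames** by
$$z_n(v)=z,\qquad z_{k-1}(v)=z_k(v)+\kappa_k(v)e_{s_k}.$$
If $v+z_k(v)$ is $k$-central, then $\kappa_k(v)$ is the coin, in $X^k_{z_k(v)}$, of the cell and block containing $v$. Otherwise $\kappa_k(v)=\kappa_k^*$. The frames do not depend on $\sigma$.

In the central case, the coin is determined by $z_k(v)$ and the noise at times in
$$(\theta(v)-7L_k,\ \theta(v)-7W_k].$$
These intervals are disjoint, since $W_k>L_{k-1}$. This gives the following independence property.

**(F1)** Let $j<J\le n$. Condition on $z$, $\sigma$, the bits $\kappa^*_k$ with $k>J$, and the noise up to time $\theta(v)-7L_J$. These determine $z_J(v)$. Conditionally, $\kappa_J(v),\dots,\kappa_{j+1}(v)$ are independent with parameters $p_J,\dots,p_{j+1}$, and are independent of the noise after time $\theta(v)-7W_{j+1}$.

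In particular, each $z_k(v)$ is uniform modulo $L_k$. Put
$$\eta_j=2\sum_{k\ge j}k\delta_k,$$
so that $\eta_1<1/100$ and $\eta_j\to0$. Combining (4.1) with repeated use of Proposition 4.6(ii) gives the next property.

**(F2)** With probability at least $1-\eta_j$, the site $v+z_k(v)$ is $k$-central and $\mathcal E_k(v)$ holds for all $j\le k\le n$. In that case $X^n_z=X^j_{z_j(v)}$ on $B(v,W_j)$.

If two adjacent sites are both central at all levels above $k$, then they use the same coins at those levels. Their level-$j$ frames then differ by at most $k$. Summing over the highest level at which one of them is not central gives the last property.

**(F3)** If $v$ and $v'$ are adjacent, then $\mathsf E|z_j(v)-z_j(v')|\le\eta_j$.

### 5.2 Existence and extremality

Let $\mathcal P_t$ be the $\sigma$-algebra generated by the spins at times at most $t$.

**Proposition 5.1.** *The measures $\mu^n_\nu$ converge weakly to a measure $\mu_\nu$, uniformly in $\nu$. Under $\mu_\nu$, the $\sigma$-algebra $\bigcap_t\mathcal P_t$ is trivial.*

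*Proof.* Let $\psi$ be a function of the spins in $B(0,W_j)$ with $|\psi|\le1$. Put $\Psi(\sigma,z')=\mathsf E_\omega\psi(X^j_{z'})$. Only noise after time $-7W_{j+1}$ enters this expression.

For $j<J\le n$, let $\mathcal F_J$ be the conditioning in (F1) at $v=0$. Let $\Delta_J$ be a sum of independent steps $\kappa_ke_{s_k}$ over $j<k\le J$, where $\kappa_k$ has parameter $p_k$. Then (F1) and (F2) give
$$\big\|\mathsf E[\psi(X^n_z)\mid\mathcal F_J]-\mathsf E_{\Delta_J}\Psi(\sigma,z_J(0)+\Delta_J)\big\|_1\le2\eta_j.\tag{5.1}$$
Taking expectations gives $|\mu^n_\nu(\psi)-\mu^j_\nu(\psi)|\le2\eta_j$, which proves uniform convergence.

The function $\Psi(\sigma,z')$ depends only on the pair
$$\big(\sigma(\cdot+z_1'),\ z'\bmod L_j\big)\in\{0,1\}^{\mathbb Z}\times(\mathbb Z/L_j\mathbb Z)^9.$$
For $z'=z_J(0)$, this pair has law $\nu\otimes\text{uniform}$. The natural $\mathbb Z^9$-action on such pairs is ergodic, because $\nu$ is totally ergodic.

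Every direction occurs infinitely often among the $s_k$. So by Lemma 4.5, the laws of $\Delta_J$ are asymptotically translation-invariant in total variation. The mean ergodic theorem now shows that the second term in (5.1) tends to $\mu^j_\nu(\psi)$ in $L^1$ as $J\to\infty$, at a rate independent of $n$.

All spins at times at most $-7L_J$ are $\mathcal F_J$-measurable. Letting $n\to\infty$, we obtain
$$|\operatorname{Cov}_{\mu_\nu}(\psi,\psi')|\le4\eta_j+o_{J\to\infty}(1),$$
uniformly over local $\mathcal P_{-7L_J}$-measurable functions $\psi'$ with $|\psi'|\le1$. By approximation this extends to non-local $\psi'$. Since $j$ can be arbitrarily large, the intersection is trivial. ∎

**Proposition 5.2.** *The measure $\mu_\nu$ is a homogeneous pure phase of $\mathcal H$ at inverse temperature $\beta$. Its entropy is $\mathrm H(\pi_\beta)$.*

*Proof.* For $X\sim\mu_\nu$, define $\omega$ by (3.1). Order $\mathbb Z^9$ by time, breaking ties lexicographically, and denote this invariant order by $\prec$.

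Any fixed finite window lies inside one cell of $X^n_z$ with probability tending to $1$. Hence, under $\mu_\nu$, each $\omega(v)$ has law $\pi_\beta$ and is independent of $X_{\prec v}$. Given $X_{\prec v}$, the variables $X(v)$ and $\omega(v)$ determine each other. So
$$\mathrm h(\mu_\nu)=\mathrm H(X(0)\mid X_{\prec0})=\mathrm H(\pi_\beta).$$

Next we check the Gibbs property, as in [GKLM]. Let $D$ be a finite set of sites later than $t$, containing every site later than $t$ that its members read. Given $\mathcal P_t$, the law of $X_D$ is $\prod_{v\in D}\pi_\beta(\omega(v))$. If $D$ contains a finite set $D_0$ and all sites that read $D_0$, it follows that the law of $X_{D_0}$ given $\mathcal P_t$ and $X_{D\setminus D_0}$ is the Gibbs kernel of $\beta\mathcal H$. Now let $D$ increase to the set of all sites later than $t$.

Finally, let $\mathcal T$ be the full tail $\sigma$-algebra. For large cubes $D$, the Markov property gives
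$$\mathrm H(X_D\mid\mathcal T)\ge\mathrm H(X_D\mid X_{D^c})\ge\mathrm H(X_D)-o(|D|).$$
On the other hand, the chain rule in the order $\prec$ and the invariance of $\mathcal T$ give
$$\limsup_D\frac{\mathrm H(X_D\mid\mathcal T)}{|D|}\le\mathrm H(X(0)\mid X_{\prec0},\mathcal T)=\mathrm H(\omega(0)\mid X_{\prec0},\mathcal T).$$
The last quantity must therefore equal $\mathrm H(\pi_\beta)$. Thus each $\omega(v)$ is independent of $X_{\prec v}$ and $\mathcal T$ jointly.

It follows that the noise after time $t$ is independent of $\mathcal P_t\vee\mathcal T$. But $X$ is a function of that noise and $\mathcal P_t$. Hence $\mathcal T\subseteq\mathcal P_t$ modulo null sets, for every $t$. By Proposition 5.1, $\mathcal T$ is trivial. ∎

*Proof of Theorem A.* Let $\nu_p$ be i.i.d. with parameter $p\in[0,1]$, and let $a(p)$ be the mean of the scenery bit under $\mu_{\nu_p}$. The corresponding mean under $\mu^n_{\nu_p}$ is a polynomial in $p$. So $a$ is continuous, by the uniform convergence in Proposition 5.1.

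Apply (F2) with $j=1$, together with Proposition 4.6(i) and Lemma 2.2(a). With probability at least $98/100$, the scenery bit at the origin equals the value of $\sigma$ at the first coordinate of $z_0(0)$. Hence $a(0)\le2/100$ and $a(1)\ge98/100$. The intermediate value theorem completes the proof. ∎

## 6 Recovering the entropy of the scenery

### 6.1 The invariant

Austin [Au] recovers the scenery entropy of a random walk from the information shared by its past and future. We use the information shared by two distant parallel lines. Here the scenery contributes at linear order, so ordinary mutual information suffices.

Given a probability-preserving $\mathbb Z^9$-action with measure $\mu$, a finite-valued function $\psi$ and $L\in\mathbb N$, form the words
$$Y=(\psi\circ T^{ae_1})_{0\le a<L},\qquad Y'=Y\circ T^{Le_2}.$$
Define
$$\mathcal J(\mu)=\sup_\psi\ \limsup_{L\to\infty}\frac{\mathrm I(Y;Y')}L.$$
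Clearly $\mathcal J$ cannot increase on passing to a factor.

We will use Fano's inequality in the following form. Suppose that two random words of length $L$ over $q$ letters differ in at most $\delta L$ places on average, where $\delta\le1/2$. Then the conditional entropy of either given the other is at most
$$L\big(\mathrm H(\delta,1-\delta)+\delta\log q\big).\tag{6.1}$$
Consequently, for a random field, it is enough to use local functions $\psi$ in the definition of $\mathcal J$. In particular, $\mathcal J$ vanishes on i.i.d. fields and is unchanged by taking a product with one.

**Theorem 6.1.** $\mathcal J(\mu_\nu)=\mathrm h(\nu)$.

### 6.2 Evaluating the invariant

*Proof of Theorem 6.1.* For fixed local $\psi$ and fixed $L$, the mutual information is continuous in the measure. So it suffices to estimate it for $X^n_z$, uniformly in large $n$. We let $L\to\infty$ and then $j\to\infty$. Below, $o_j(1)$ denotes a quantity that tends to $0$ with $j$, uniformly in $L$ and $n$.

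Join the two segments underlying $Y$ and $Y'$ by the segment from $0$ to $Le_2$. This gives a tree with fewer than $3L$ edges. Let $\Theta$ record $z_j(0)\bmod L_j$ and the increments of $z_j$ along these edges. Let $V$ be the sum of the norms of those increments.

A $\mathbb Z^9$-valued variable of small expected norm has small entropy. So (F3) gives
$$\mathsf EV\le3\eta_jL,\qquad\mathrm H(\Theta)\le9\log L_j+o_j(1)L.\tag{6.2}$$
Let $\tilde\sigma$ be $\sigma$ shifted by the first coordinate of $z_j(0)$. It has law $\nu$ and is independent of $(\omega,\Theta)$.

*Upper bound.* Fix a local $\psi$, and take $j$ so large that $\psi$ depends only on $B(0,W_j)$. Put $\zeta=\sqrt{\eta_j}$.

Define words $\tilde Y$ and $\tilde Y'$ by using the letter $\psi(T^vX^j_{z_j(v)})$ at $v$ if $V\le\zeta L$, and a fixed letter otherwise. By (F2) and (6.2), each letter differs from the original with probability at most $\eta_j+3\zeta$.

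Let $\Sigma$ be the restriction of $\tilde\sigma$ to $[-2\zeta L,L+2\zeta L]$. For large $L$, the word $\tilde Y$ is a function of $\Theta$, $\Sigma$ and the noise $\omega_1$ within distance $8RL_j$ of its segment. Likewise $\tilde Y'$ is a function of $\Theta$, $\Sigma$ and the noise $\omega_2$ near the other segment. For large $L$, the variables $\Sigma,\omega_1,\omega_2$ are independent. Therefore
$$\mathrm I(\tilde Y;\tilde Y')\le2\mathrm H(\Theta)+\mathrm I\big((\Sigma,\omega_1);(\Sigma,\omega_2)\big)=2\mathrm H(\Theta)+\mathrm H(\Sigma).$$
Together with (6.1) and (6.2), this gives $\mathcal J(\mu_\nu)\le\mathrm h(\nu)$.

*Lower bound.* Let $\psi$ record all spins in $B(0,L_j)$. For $v$ on either segment, choose $0\le b<L_j$ so that the second coordinate of $v+z_j(v)+be_2$ is divisible by $L_j$. This choice is determined by $\Theta$. The sites
$$v+be_2+ae_8,\qquad0\le a<L_j,$$
lie outside all $j$-holes in the frame $z_j(v)$.

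Apply (F2) at level $j+1$, together with Proposition 4.6(i) and (E2). With probability at least $1-\eta_j$, the majority of the scenery bits at these sites equals $\tilde\sigma(v_1+d(v))$, where $d(v)$ is the first coordinate of $z_j(v)-z_j(0)$.

As $v$ traverses either segment, the integers $v_1+d(v)$ cover all but at most $3V$ points of $[0,L)$. Indeed, at most $V$ points are missed at each end, and at most $V$ are jumped over. So the word $\Sigma_0=\tilde\sigma|_{[0,L)}$ can be guessed from either $(Y,\Theta)$ or $(Y',\Theta)$ with at most $10\eta_jL$ errors on average. Applying (6.1) with $q=2$ gives
$$\begin{aligned}\mathrm I(Y;Y')&\ge\mathrm H(\Sigma_0)-\mathrm H(\Sigma_0\mid Y,\Theta)-\mathrm H(\Sigma_0\mid Y',\Theta)-2\mathrm H(\Theta)\\&\ge(\mathrm h(\nu)-o_j(1))L-18\log L_j.\end{aligned}$$
This proves the reverse inequality. ∎

*Proof of Theorem B.* Part 1 is Proposition 5.2. Parts 2 and 3 follow from Theorem 6.1, since $\mathcal J$ is monotone under factor maps and vanishes on i.i.d. fields. ∎

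*Proof of Corollary C.* We use the usual passage from potentials to subshifts [BS, Hä]. Choose $\beta\ge\beta_0$ such that $q=e^\beta$ is an integer. Give each site an additional symbol in $\{1,\dots,q\}$, and require it to equal $1$ wherever the rule $\Phi$ is violated.

This defines a subshift of finite type. It is strongly irreducible: any spin configuration is allowed, and the additional symbol $1$ is always allowed.

Given the $\prec$-past, the constraint at a site permits exactly $K=2q+|S|-2$ symbols. So every invariant measure has entropy at most $\log K$. Decorate $\mu_\nu$ by choosing independent uniform symbols wherever the rule is obeyed. The conditional law of the symbol at a site is then uniform on those $K$ possibilities, so the decorated measure has maximal entropy.

It is a factor of the product of $\mu_\nu$ with an i.i.d. field. That product has trivial tail, so the decorated measure is K. It also has $\mu_\nu$ as a factor, so its value of $\mathcal J$ is $\mathrm h(\nu)$. Taking $\nu=\nu_p$ for $0\le p\le1/2$ completes the proof. ∎

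## 7 Further questions and directions

The construction spends seven dimensions on protecting the labels and two on agreeing about coins. I have not tried to optimize this, and the proof says nothing about $2\le d\le8$.

**Question 7.1.** *Does Theorem A hold in dimension two or three?*

Our Hamiltonian is special, since its Boltzmann weights are the transition probabilities of an automaton. This is why all the phases $\mu_\nu$ have exactly the same free energy, and a small perturbation may well select among them.

**Question 7.2.** *Can infinitely many homogeneous pure phases coexist throughout an open set of interactions of a given range?*

Finally, the displacements that erase the position of the scenery occur on very sparse scales, and the argument gives no useful rate of mixing.

**Question 7.3.** *Can one finite-range model have infinitely many homogeneous pure phases with exponential decay of correlations?*
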